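\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\title[Pairs and terminal singularities]{Minimal log discrepancies of pairs and of terminal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Cl}{Cl}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{step}{Step}

\begin{document}

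\begin{abstract}
We prove that the ascending chain condition for minimal log discrepancies of terminal singularities without boundary, taken in all dimensions, is equivalent to the same condition for log canonical pairs with coefficients in any DCC set whose closure consists of rational numbers. The same constructions reduce the lower semicontinuity of minimal log discrepancies to the case of terminal varieties.
\end{abstract}

\maketitle

\section{Introduction}

The minimal log discrepancy $\mld(x;X,\Delta)$ of a log canonical pair at a point $x$ is the least log discrepancy of a divisor with centre $x$. Shokurov's ACC conjecture predicts that these numbers satisfy the ascending chain condition (ACC) when the dimension is fixed and the coefficients of $\Delta$ lie in a set satisfying the descending chain condition (DCC). Together with Ambro's lower semicontinuity conjecture \cite{amb99}, it implies the termination of flips \cite{sho}. The known cases include surfaces \cite{ale}, toric pairs \cite{bor,amb06}, terminal threefolds \cite{hll} and smooth threefolds \cite{kaw}.

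Terminal singularities without boundary are the smallest class needed to run the minimal model program, and one may ask whether the conjectures follow from this case alone. The closest result known to us is due to Han and Liu \cite{hl}. They derive termination from the two conjectures for terminal pairs together with a third hypothesis, the ACC for exceptionally non-canonical pairs. Thus their reduction involves both boundaries and non-canonical singularities.

In this paper we show that both can be removed if the dimension is allowed to grow.

\begin{theo}\label{main}
The following are equivalent.
\begin{enumerate}[(i)]
\item For every $n$, the minimal log discrepancies at closed points of $n$-dimensional $\Q$-factorial terminal varieties satisfy the ACC.
\item For every $n$ and every DCC set $\Gamma\subset[0,1]$ with $\overline{\Gamma}\subset\Q$, the minimal log discrepancies at closed points of $n$-dimensional log canonical pairs with coefficients in $\Gamma$ satisfy the ACC.
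\end{enumerate}
\end{theo}

This covers all finite sets of rational numbers and the standard and hyperstandard sets. The theorem is an equivalence, and we do not prove the ACC conjecture itself. For an arbitrary real DCC set we show that (i) implies the conjecture on smooth varieties, and that in general it reduces the conjecture to finite sets of coefficients (Theorem \ref{real}). Finite sets containing an irrational number are the one case that we cannot reduce to (i).

Theorem \ref{main} rests on the following unconditional statement. A unit fraction is a number $1/m$ with $m$ a positive integer.

\begin{theo}\label{realization}
Let $(X,\Delta=\sum_{i=1}^p b_iD_i)$ be a $\Q$-factorial klt pair of dimension $n$, where the $D_i$ are distinct prime divisors and $b_i>0$. Suppose that $1-b_i$ is a sum of $\ell_i$ unit fractions. Then there is a $\Q$-factorial terminal variety $Z$ of dimension $n+2+\sum_i(\ell_i-1)$ such that, for every closed point $x\in X$, some point $\zeta\in Z$, not necessarily closed, satisfies
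\[
\mld(\zeta;Z,0)=\mld(x;X,\Delta)+1.
\]
\end{theo}

The dimension of $Z$ depends neither on the Cartier indices of $K_X$ and the $D_i$ nor on the denominators of the unit fractions. The same construction reduces lower semicontinuity to terminal varieties (Theorem \ref{lsc}). Hence the termination of log canonical flips with rational boundary follows from two statements about terminal singularities without boundary (Corollary \ref{termination}).

Here is an outline of the proofs. A component $D$ with coefficient $1-c_1-c_2$ can be replaced by two sections of the total space of $\OO_X(D)$, with coefficients $1-c_1$ and $1-c_2$. Repeating this, we reach coefficients of the form $1-1/m$. Next we pass to the total space of $L\oplus L^{-1}$ for the $\Q$-divisor $L=K_X+\Delta$. The boundary is absorbed into multiple fibres, the singularities become canonical, and the relevant log discrepancies increase by exactly one. A terminalization then gives Theorem \ref{realization}.

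For a fixed rational number $b$, this treats all the coefficients $b-1/m$ in a single dimension. These coefficients lie so close together that, by concavity, a sudden drop of minimal log discrepancies near $b$ would produce values which are dense in an interval. The ACC for terminal singularities excludes this, and Theorem \ref{main} follows.

All varieties are quasi-projective over $\C$ and of positive dimension.

\section{Preliminaries}

We first fix the notation for log discrepancies.

\begin{defi}[cf. \cite{amb99}]
A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective $\R$-divisor such that $K_X+\Delta$ is $\R$-Cartier. For a prime divisor $E$ over $X$, we write $a(E;X,\Delta)$ for its log discrepancy and $c_X(E)$ for its centre, which is a closed subvariety of $X$. If the pair is log canonical and $\xi\in X$ is a point of positive codimension, we set
\[
\mld(\xi;X,\Delta)=\min\bigl\{a(E;X,\Delta)\mid c_X(E)=\overline{\{\xi\}}\bigr\}.
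\]
At the generic point we set $\mld=0$. We write $\dim\xi$ for the dimension of $\overline{\{\xi\}}$.
\end{defi}

The minimum is computed on any log resolution on which the inverse image of $\overline{\{\xi\}}$ is part of the simple normal crossing divisor. Suppose that $X$ is $\Q$-factorial. Then, on the convex set of $c\in\R_{\ge0}^p$ for which $(X,\sum c_iD_i)$ is log canonical, the function $\mld(\xi;X,\sum c_iD_i)$ is the minimum of finitely many affine functions. It is therefore continuous and concave. It is also non-negative, and non-increasing in each variable.

\begin{prop}[{\cite[\S2]{amb99}}]\label{generic}
Let $(X,\Delta)$ be log canonical and $\xi\in X$. Then
\[
\mld(x;X,\Delta)=\mld(\xi;X,\Delta)+\dim\xi
\]
for all closed points $x$ of a dense open subset of $\overline{\{\xi\}}$.
\end{prop}

We collect the other results that we use.

\begin{theo}\label{known}
\begin{enumerate}[(a)]
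\item \textup{(\cite[Theorem 10.4]{fuj}, \cite[Corollary 1.4.3]{bchm})} A log canonical pair has a projective crepant $\Q$-factorial dlt model, whose boundary is the strict transform plus the reduced exceptional divisor. A canonical variety has a projective crepant $\Q$-factorial terminal model.
\item \textup{(\cite[18.22]{kol})} If $(X,\sum b_iD_i)$ is $\Q$-factorial and log canonical and the $D_i$ have a common point, then $\sum b_i\le\dim X$.
\item \textup{(\cite[Theorem 1.1]{hmx})} The log canonical thresholds of $\Q$-Cartier prime divisors, with respect to log canonical pairs of fixed dimension with coefficients in a fixed DCC set, satisfy the ACC.
\item \textup{(\cite[Theorem 5.6]{hls})} Fix $n$ and $b\in(0,1]^p$, and let $V\subset\R^p$ be the smallest rational affine subspace containing $b$. There is a neighbourhood $U$ of $b$ in $V$ with the following property. If $\dim X\le n$, the $D_i$ are distinct prime divisors, and $(X,\sum b_iD_i)$ is log canonical, then $(X,\sum c_iD_i)$ is log canonical for all $c\in U$.
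\item \textup{(\cite[Theorem 1.2]{nak})} The minimal log discrepancies of log canonical pairs on smooth varieties of fixed dimension, with coefficients in a fixed finite set of real numbers, satisfy the ACC.
\end{enumerate}
\end{theo}

Parts (d) and (e) are needed only for irrational coefficients. The next definition records what our constructions preserve.

\begin{defi}\label{lift}
Let $(X,\Delta)$ be log canonical. A \emph{lift with shift $e$} of $(X,\Delta)$ consists of a log canonical pair $(Y,\Delta_Y)$, a dominant morphism $\pi:Y\to X$ and a closed subset $T\subset Y$ with the following properties.
\begin{enumerate}
\item[(L1)] If $G$ is a divisor over $Y$ whose centre lies in $T$ and does not dominate $X$, then there is a divisor $E$ over $X$ such that
\[
c_X(E)=\overline{\pi(c_Y(G))},\qquad a(G;Y,\Delta_Y)\ge a(E;X,\Delta)+e.
\]
\item[(L2)] If $E$ is a divisor over $X$, then there is a divisor $G$ over $Y$ whose centre lies in $T$ such that
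\[
c_X(E)=\pi(c_Y(G)),\qquad a(G;Y,\Delta_Y)=a(E;X,\Delta)+e.
\]
\end{enumerate}
\end{defi}

\begin{rem}\label{formal}
A proper crepant birational morphism is a lift with $T=Y$ and $e=0$. Lifts can be composed: given a further lift $\pi':Y'\to Y$ with subset $T'$ and shift $e'$, use the subset $T'\cap\pi'^{-1}(T)$ and the shift $e+e'$.

Let $x\in X$ be a closed point. Apply (L2) to a divisor computing $\mld(x;X,\Delta)$, and let $\zeta$ be the generic point of $c_Y(G)$. Then (L1) gives
\[
\mld(\zeta;Y,\Delta_Y)=\mld(x;X,\Delta)+e.
\]
\end{rem}

Our lifts will be total spaces of sums of $\Q$-divisors. For one divisor this construction goes back to Demazure \cite{dem}. The comparison of a pair with the total space of a sum of line bundles, with the coordinate hyperplanes added to the boundary, is used in \cite{ko}.

\begin{defi}
For $\Q$-Cartier $\Q$-divisors $L_1,\dots,L_r$ on a normal variety $X$, we set
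\[
Y(L_1,\dots,L_r)=\Spec_X\bigoplus_{j\in\mathbf{Z}_{\ge0}^r}\OO_X\Bigl(\Bigl\lfloor\sum_i j_iL_i\Bigr\rfloor\Bigr)z^j .
\]
For a divisor $E$ over $X$ and $\alpha\in\Q^r$, let $w_{E,\alpha}$ be the valuation of $\C(X)(z_1,\dots,z_r)$ given by
\[
w_{E,\alpha}\Bigl(\sum_j g_jz^j\Bigr)=\min_j\bigl(\ord_E g_j+\langle j,\alpha\rangle\bigr).
\]
\end{defi}

\begin{lem}\label{total}
The scheme $Y=Y(L_1,\dots,L_r)$ is a normal variety. Let $\pi:Y\to X$ be the projection.
\begin{enumerate}[(1)]
\item The inverse image of a closed subset of codimension at least two has codimension at least two.
\item Exactly one prime divisor of $Y$ lies over a given prime divisor $P\subset X$. Its valuation is proportional to $w_{P,\alpha}$, where $\alpha_i=\ord_PL_i$.
\item If $E$ is a divisor over $X$ and $\alpha_i\ge\ord_EL_i$ for all $i$, then $w_{E,\alpha}$ has a centre on $Y$, and $\pi$ maps this centre onto $c_X(E)$.
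\end{enumerate}
\end{lem}

\begin{proof}
Choose $N>0$ such that all the $NL_i$ are Cartier. The algebra defining $Y$ is a finite module over $\Sym(\bigoplus_i\OO_X(NL_i)z_i^N)$. So $Y$ is finite over a vector bundle of rank $r$. This shows that $Y$ is a variety and proves (1).

Over an affine open subset of $X$, the algebra is the intersection of $\C(X)[z_1,\dots,z_r]$ with the valuation rings listed in (2). Hence it is normal. Every height one prime of a Krull domain occurs in any family of discrete valuations of finite character defining it, so no other divisor can lie over $P$. At least one does, because a local equation of $P$ is not a unit over the generic point of $P$. This proves (2).

In (3), work over an affine open subset meeting $c_X(E)$. If $\divi(g)+\sum j_iL_i\ge0$, then $\ord_Eg+\langle j,\alpha\rangle\ge0$. So $w_{E,\alpha}$ is non-negative on the algebra. The ideal of its centre is graded, and its part of degree zero is the ideal of $c_X(E)$. Thus the centre lies over $c_X(E)$ and contains the zero section over $c_X(E)$.
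\end{proof}

We shall compute log discrepancies by comparison with a product.

\begin{lem}\label{product}
Let $(X,\Delta)$ be log canonical, let $F=(\PP^1)^r$, and let $B$ be a boundary on $F$ with simple normal crossing support. Set $\Theta=\Delta\times F+X\times B$.
\begin{enumerate}[(1)]
\item For a divisor $E$ over $X$, we have $a(E\times F;X\times F,\Theta)=a(E;X,\Delta)$.
\item Let $G$ be a divisor over $X\times F$ whose centre does not dominate $X$. Then the image of this centre is the centre of a divisor $E$ over $X$ with $a(G;X\times F,\Theta)\ge a(E;X,\Delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is clear. In (2), the restriction of $\ord_G$ to $\C(X)$ is non-trivial. It is therefore equal to $d\ord_E$ for a divisor $E$ over $X$ and an integer $d\ge1$ (apply \cite[Lemma 4.1]{bhj} $r$ times). Take a smooth model $X'$ containing $E$, and shrink it around the generic point of $E$ so that $E$ is smooth and the crepant pull-back of $\Delta$ is $(1-a)E$, where $a=a(E;X,\Delta)$. Then
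\[
a(G;X\times F,\Theta)=a(G;X'\times F,E\times F+X'\times B)+da\ge a,
\]
since the pair on the right is log canonical.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{From klt pairs to terminal varieties}

This subsection proves Theorem \ref{realization}. We begin by splitting one coefficient into two.

\begin{prop}\label{split}
Let $(X,\Delta)$ be a $\Q$-factorial klt pair. Write
\[
\Delta=\Delta'+(1-c_1-c_2)D,
\]
where $D$ is a prime divisor not contained in the support of $\Delta'$, and $c_1,c_2$ are positive rational numbers with $c_1+c_2<1$. Then there is a $\Q$-factorial klt lift $(Y,\Delta_Y)$ with shift $0$ such that $\dim Y=\dim X+1$. The coefficients of $\Delta_Y$ are those of $\Delta'$ together with $1-c_1$ and $1-c_2$.
\end{prop}

\begin{proof}
Set $Y=Y(-D)$, with variable $z$. Over the smooth locus of $X$ this is a line bundle with fibre coordinate $w=fz$, where $f$ is a local equation of $D$. By Lemma \ref{total}(1), all computations with divisors can be made there. In particular $\Cl(Y)=\pi^*\Cl(X)$, so $Y$ is $\Q$-factorial, and prime divisors pull back to prime divisors.

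Let $H_0$ and $H_1$ be the closures of the sections $w=0$ and $w=f$, and set
\[
\Delta_Y=\pi^*\Delta'+(1-c_1)H_0+(1-c_2)H_1.
\]
Choose a rational top form $\omega$ on $X$. Put $K_X=\divi(\omega)$ and $K_Y=\divi(\omega\wedge dz)$. Since $z=w/f$, we have
\[
\divi(z)=H_0-\pi^*D,\quad \divi(z-1)=H_1-\pi^*D,\quad K_Y=\pi^*(K_X-D).
\]
It follows that
\begin{equation}\label{crepant}
K_Y+\Delta_Y=\pi^*(K_X+\Delta)+(1-c_1)\divi(z)+(1-c_2)\divi(z-1).
\end{equation}

Consider the klt boundary
\[
B=(1-c_1)[0]+(1-c_2)[1]+(c_1+c_2)[\infty]
\]
on $\PP^1$. Formula \eqref{crepant} holds in the same form for $(X\times\PP^1,\Delta\times\PP^1+X\times B)$, with the same form $\omega\wedge dz$. Hence every divisor over $Y$ has the same log discrepancy for the two pairs.

By Lemma \ref{product}(2), and because $(\PP^1,B)$ is klt, the pair $(Y,\Delta_Y)$ is klt. The same lemma gives (L1) with $T=Y$. For (L2), take $G=E\times\PP^1$, whose valuation is $w_{E,0}$. Since $0\ge\ord_E(-D)$, Lemmas \ref{total}(3) and \ref{product}(1) show that $G$ has the required properties.
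\end{proof}

The second construction removes the boundary and improves the singularities at the same time.

\begin{prop}\label{remove}
Let $(X,\Delta)$ be a klt pair whose coefficients have the form $1-1/m$ with $m$ a positive integer. Then there is a lift $(Z,0)$ with shift $1$ such that $Z$ is canonical and $\dim Z=\dim X+2$.
\end{prop}

\begin{proof}
Put $K_X=\divi(\omega)$ and $L=K_X+\Delta$. Let $Z=Y(L,-L)$, with variables $u$ and $v$. The function $t=uv$ is regular on $Z$, and we set $T=\{t=0\}$. Let $E_u$ and $E_v$ be the closures of the lines $u=0$ and $v=0$ in the generic fibre. Define $K_Z$ by the form
\[
\Omega=\omega\wedge\frac{du}{u}\wedge\frac{dv}{v}.
\]

\begin{claim}
We have
\[
\divi(u)=E_u+\pi^*L,\qquad \divi(t)=E_u+E_v,\qquad K_Z+\divi(t)=\pi^*L.
\]
\end{claim}

\begin{proof}
The formulas hold on the generic fibre. By Lemma \ref{total}, it remains to check them along the divisor $Q$ lying over a prime divisor $P\subset X$.

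Let $f$ be a local equation of $P$, let $h=\ord_P\omega$, and let $1-1/m$ be the coefficient of $P$ in $\Delta$, with $m=1$ allowed. Then $\lambda=\ord_PL=h+1-1/m$ has denominator exactly $m$. So $\ord_Q$ is the monomial valuation with
\[
\ord_Qf=m,\qquad\ord_Qu=m\lambda,\qquad\ord_Qv=-m\lambda.
\]
Since $\ord_Q\pi^*L=m\lambda$, the first two formulas follow.

Over the generic point of $P$, the form $f^{-h-1}\Omega$ generates the logarithmic canonical sheaf of $X\times(\PP^1)^2$ with respect to $P\times(\PP^1)^2$ and the toric boundary. The divisor $Q$ is toroidal for this structure, so this form has a simple pole along $Q$. Therefore $\ord_Q\Omega=m(h+1)-1=m\lambda$, which gives the third formula.
\end{proof}

In particular $K_Z$ is $\Q$-Cartier. It is Cartier on $Z\setminus T$, because $K_Z=\divi(u/t)-E_u$.

Let $B$ be the toric boundary of $F=(\PP^1)^2$, and define $\Theta$ as in Lemma \ref{product}. With the form $\Omega$, the divisor $K_{X\times F}+\Theta$ is also the pull-back of $L$. Thus every divisor $G$ over $Z$ satisfies
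\begin{equation}\label{shift}
a(G;Z,0)=a(G;X\times F,\Theta)+\ord_Gt.
\end{equation}
If $c_Z(G)\subset T$, then $\ord_Gt\ge1$. So (L1) follows from Lemma \ref{product}(2).

Next we check that $Z$ is canonical. If $c_Z(G)$ dominates $X$, then $a(G;Z,0)\ge1$ because the generic fibre is smooth. Otherwise the first term on the right of \eqref{shift} is positive, since $(X,\Delta)$ is klt. If $c_Z(G)\subset T$, this gives $a(G;Z,0)>1$. If not, then $K_Z$ is Cartier at the generic point of $c_Z(G)$, so $a(G;Z,0)$ is a positive integer.

It remains to prove (L2). Given $E$, put $s=\lceil\ord_EL\rceil$ and $\alpha=(s,1-s)$. Then $s\ge\ord_EL$ and $1-s\ge-\ord_EL$. By Lemma \ref{total}(3), the valuation $w_{E,\alpha}$ has a centre on $Z$ which maps onto $c_X(E)$. This centre lies in $T$, because $w_{E,\alpha}(t)=1$.

Choose $g\in\C(X)$ with $\ord_Eg=1$. In the coordinates $u/g^s$ and $v/g^{1-s}$, our valuation is that of the divisor $G=E\times F$. This change of coordinates is defined over $X$ and preserves $\Omega$, so it preserves the log discrepancies of $(X\times F,\Theta)$. Lemma \ref{product}(1) and \eqref{shift} now give $a(G;Z,0)=a(E;X,\Delta)+1$.
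\end{proof}

\begin{rem}
For $(\mathbf{A}^1,(1-1/m)[0])$, the variety $Z$ is the terminal quotient singularity $\frac1m(1,1,-1)$, whose minimal log discrepancy is $1+1/m$. Adding two opposite weights is a familiar operation on cyclic quotient singularities (cf. \cite{rei,bor}). Proposition \ref{remove} performs it on an arbitrary index one cover.
\end{rem}

\begin{proof}[Proof of Theorem \ref{realization}]
Apply Proposition \ref{split} $\sum_i(\ell_i-1)$ times, splitting off one unit fraction each time. All coefficients then have the form $1-1/m$. Apply Proposition \ref{remove}, and take a crepant $\Q$-factorial terminal model by Theorem \ref{known}(a). The composite is a lift of $(X,\Delta)$ with shift $1$, and Remark \ref{formal} gives the result.
\end{proof}

\subsection{Varying the coefficients}

The implication (ii)$\Rightarrow$(i) of Theorem \ref{main} is trivial. Throughout this subsection we assume (i).

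Let $\Sigma_N\subset\R$ be the closure of the set of numbers $\mld(\zeta;Z,0)-1$, where $\zeta$ is any point of a $\Q$-factorial terminal variety $Z$ of dimension at most $N$. By Proposition \ref{generic}, this set is contained in finitely many translates of the sets in (i). The closure of an ACC set is an ACC set, since a strictly increasing sequence stays strictly increasing after a sufficiently small change of each term. Hence $\Sigma_N$ satisfies the ACC. In particular it is bounded above and contains no interval of positive length.

We now show that minimal log discrepancies are uniformly continuous as the coefficients increase to a given limit. On a fixed germ, such control is obtained in \cite{mn} from a conjectural bound on the divisors computing them. We write $\one=(1,\dots,1)$.

\begin{prop}\label{uniform}
Fix $n$ and $b\in(0,1]^p$. Consider all functions
\[
\varphi(c)=\mld\Bigl(x;X,\sum_{i=1}^p c_iD_i\Bigr),
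\]
where $X$ is a $\Q$-factorial klt variety of dimension at most $n$, $x$ is a closed point, the $D_i$ are distinct prime divisors, and $(X,\sum b_iD_i)$ is log canonical.
\begin{enumerate}[(1)]
\item These functions are bounded above by a constant $M>0$ depending only on $n$.
\item If $b\in\Q^p$, then $\varphi(b)\in\Sigma_N$ for some $N$ depending only on $n$ and $b$.
\item For every $\epsilon>0$ there is $\delta$ with $0<\delta<\min_i b_i$, depending only on $n$, $b$ and $\epsilon$, such that $\varphi(b-\delta\one)\le\varphi(b)+\epsilon$.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem \ref{realization}, $\varphi(0)\in\Sigma_{n+2}$. Since $\varphi\le\varphi(0)$, this proves (1).

Suppose that $b$ is rational. Then each $1-b_i$ is a sum of finitely many unit fractions, the sum being empty if $b_i=1$. Consider the points
\begin{equation}\label{grid}
c=\Bigl(b_1-\frac1{m_1},\dots,b_p-\frac1{m_p}\Bigr),\qquad m_i\in\mathbf{Z},\quad m_i>\frac1{b_i}.
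\end{equation}
The pair $(X,\sum c_iD_i)$ is klt, because $X$ is klt and $c\le\theta b$ for some $\theta<1$. Each $1-c_i$ is a sum of unit fractions whose number is independent of $m_i$. By Theorem \ref{realization}, there is $N=N(n,b)$ such that $\varphi(c)\in\Sigma_N$ for all the points \eqref{grid}. Letting the $m_i$ tend to infinity proves (2).

We prove (3) first for rational $b$. Cover $[0,M]$ by finitely many consecutive intervals of length $\epsilon/2$. Each contains an open interval disjoint from the closed set $\Sigma_N$. So there is $\gamma>0$ such that every subinterval of $[0,M]$ of length $\epsilon$ contains an open interval of length $\gamma$ disjoint from $\Sigma_N$. Choose an integer $m$ with $1/m<\min_ib_i$ and $M/m<\gamma$, and set $\delta=1/m$.

Start from $c^0=b-\delta\one$, and increase the denominators in \eqref{grid} by one, one at a time and in cyclic order. This gives points $c^0\le c^1\le\cdots$ converging to $b$. Suppose that $c^{j+1}$ is obtained from $c^j$ by replacing $m_i$ with $m_i+1$. Let $c'$ be obtained from $c^j$ by replacing its $i$-th coordinate with $b_i$. Then
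\[
c^{j+1}=\frac{m_i}{m_i+1}\,c^j+\frac1{m_i+1}\,c'.
\]
Since $\varphi$ is concave and $\varphi(c')\ge0$, we get
\[
0\le\varphi(c^j)-\varphi(c^{j+1})\le\frac{\varphi(c^j)}{m_i+1}<\gamma.
\]
Thus $\varphi(c^j)$ is a non-increasing sequence in $\Sigma_N$ which converges to $\varphi(b)$ and cannot cross a gap of length $\gamma$. It follows that $\varphi(c^0)\le\varphi(b)+\epsilon$.

Finally let $b$ be arbitrary, and take $V$ and $U$ as in Theorem \ref{known}(d). We may assume that all coordinates of points of $U$ exceed some $\delta_0>0$. Choose $0<\eta<1$ with $4\eta M\le\epsilon$. For a rational point $q\in U$ sufficiently close to $b$, there are $q',q''\in U$ such that
\[
q=(1-\eta)b+\eta q',\qquad b=(1-\eta)q+\eta q''.
\]
Take $\delta$ for $q$ and $\epsilon/2$ from the rational case. By monotonicity we may assume that $\delta<\delta_0$. Concavity gives $\varphi(q-\delta\one)\ge(1-\eta)\varphi(b-\delta\one)$ and $\varphi(b)\ge(1-\eta)\varphi(q)$. Hence
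\begin{align*}
\varphi(b-\delta\one)&\le\varphi(q-\delta\one)+\eta M\\
&\le\varphi(q)+\epsilon/2+\eta M\\
&\le\varphi(b)+\epsilon/2+2\eta M\le\varphi(b)+\epsilon.\qedhere
\end{align*}
\end{proof}

Part (1) of the next theorem contains the implication (i)$\Rightarrow$(ii), and so completes the proof of Theorem \ref{main}.

\begin{theo}\label{real}
Assume statement \textup{(i)} of Theorem \ref{main}. Let $\Gamma\subset[0,1]$ be any DCC set, and let $n$ be a positive integer.
\begin{enumerate}[(1)]
\item Suppose that the ACC fails for minimal log discrepancies at closed points of log canonical pairs of dimension at most $n$ with coefficients in $\Gamma$. Then it also fails for a finite subset of $\overline{\Gamma}\cup\{1\}$, and this subset contains an irrational number.
\item The ACC holds for log canonical pairs with coefficients in $\Gamma$ on smooth varieties of dimension at most $n$.
\end{enumerate}
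\end{theo}

\begin{proof}
Suppose that the sequence $a_k=\mld(x_k;X_k,\Delta_k)$ is strictly increasing. We pass to subsequences and shrink $X_k$ around $x_k$ whenever necessary. We may assume that $1\in\Gamma$.

\begin{step}
We reduce to the case where $X_k$ is $\Q$-factorial and klt.

In (2) there is nothing to do. In (1), take a dlt model as in Theorem \ref{known}(a). Its underlying variety is $\Q$-factorial and klt, and its coefficients lie in $\Gamma$. By Remark \ref{formal}, it has a point $\zeta_k$ with minimal log discrepancy $a_k$. We may assume that $\dim\zeta_k$ is constant. Replace $x_k$ by a general closed point of $\overline{\{\zeta_k\}}$. By Proposition \ref{generic}, this adds a constant to the $a_k$.
\end{step}

\begin{step}
We raise the coefficients to their limits.

All components of $\Delta_k$ may be assumed to contain $x_k$. The positive elements of $\Gamma$ have a minimum, so the number of components is bounded by Theorem \ref{known}(b). Thus we can write $\Delta_k=\sum_{i=1}^pb_{k,i}D_{k,i}$ with $p$ fixed, where each sequence $b_{k,i}$ is non-decreasing with limit $b_i\in\overline{\Gamma}\cap(0,1]$. We have $p\ge1$, since otherwise all the $a_k$ would lie in $\Sigma_{n+2}$.

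We claim that $(X_k,\sum_ib_iD_{k,i})$ is log canonical near $x_k$ for large $k$. Suppose that the coefficients with $i<j$ have already been raised. Let $\tau_k$ be the log canonical threshold of $D_{k,j}$ at $x_k$ with respect to
\[
\Bigl(X_k,\ \sum_{i<j}b_iD_{k,i}+\sum_{i>j}b_{k,i}D_{k,i}\Bigr).
\]
Then $\tau_k\ge b_{k,j}$. If $\tau_k<b_j$ for infinitely many $k$, the $\tau_k$ have a strictly increasing subsequence, contrary to Theorem \ref{known}(c). So the $j$-th coefficient can be raised as well, and the claim follows by induction.
\end{step}

\begin{step}
We compare the two sequences of minimal log discrepancies.

Set $\varphi_k(c)=\mld(x_k;X_k,\sum_ic_iD_{k,i})$. By Proposition \ref{uniform}(1), the limit $a=\lim a_k$ is finite. Given $\epsilon>0$, take $\delta$ as in Proposition \ref{uniform}(3). For large $k$ we have $b_i-\delta\le b_{k,i}\le b_i$ for all $i$, and so
\[
\varphi_k(b)\le a_k\le\varphi_k(b-\delta\one)\le\varphi_k(b)+\epsilon.
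\]
Hence $\varphi_k(b)$ converges to $a$, while $\varphi_k(b)\le a_k<a$. It therefore has a strictly increasing subsequence, and the ACC fails for the finite set $\{b_1,\dots,b_p\}$.

By Proposition \ref{uniform}(2), some $b_i$ is irrational. This proves (1). If the $X_k$ are smooth, we have a contradiction with Theorem \ref{known}(e), which proves (2).\qedhere
\end{step}
\end{proof}

\section{Lower semicontinuity and termination of flips}

The lifts constructed above also apply to Ambro's conjecture. Here no restriction on the coefficients is needed. We say that a log canonical pair \emph{satisfies LSC} if $x\mapsto\mld(x;X,\Delta)$ is lower semicontinuous on the closed points of $X$.

\begin{theo}\label{lsc}
If $(Z,0)$ satisfies LSC for every $\Q$-factorial terminal variety $Z$, then every log canonical pair satisfies LSC.
\end{theo}

\begin{proof}
We omit the pair from the notation when it is clear. As in \cite{amb99}, LSC is equivalent to the inequalities
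\begin{equation}\label{specialize}
\mld(x)\le\mld(\xi)+\dim\xi
\end{equation}
for all points $\xi$ and all closed points $x\in\overline{\{\xi\}}$. Indeed, LSC implies \eqref{specialize} by Proposition \ref{generic}. Conversely, let $\xi$ be a generic point of the closure of $\{x\mid\mld(x)\le c\}$. Proposition \ref{generic} gives $\mld(\xi)+\dim\xi\le c$, and then \eqref{specialize} shows that this set is closed.

It is enough to check \eqref{specialize} for $\xi$ of positive codimension. The remaining case, $\mld(x)\le\dim X$, then follows by taking a prime divisor through $x$.

\begin{claim}
If a lift $(Y,\Delta_Y)$ of $(X,\Delta)$ satisfies LSC, then so does $(X,\Delta)$.
\end{claim}

\begin{proof}
Let $E$ compute $\mld(\xi)$, take $G$ as in (L2), and let $\zeta$ be the generic point of $c_Y(G)$. Since $c_Y(G)$ maps onto $\overline{\{\xi\}}$, its fibre over $x$ is non-empty. A generic point $\zeta'$ of this fibre lies in $T$ and satisfies $\dim\zeta'\ge\dim\zeta-\dim\xi$. We use (L1), and then apply \eqref{specialize} on $Y$ to $\zeta$ and a general closed point of $\overline{\{\zeta'\}}$. This gives
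\begin{align*}
\mld(x)+e\le\mld(\zeta')&\le\mld(\zeta)+\dim\zeta-\dim\zeta'\\
&\le\mld(\xi)+e+\dim\xi.\qedhere
\end{align*}
\end{proof}

By the proof of Theorem \ref{realization}, every $\Q$-factorial klt pair with rational coefficients has a $\Q$-factorial terminal lift without boundary. Such pairs therefore satisfy LSC. The boundary of a $\Q$-factorial dlt pair is a limit of smaller rational klt boundaries. Both sides of \eqref{specialize} are continuous in the coefficients, so $\Q$-factorial dlt pairs satisfy LSC too. Finally, apply the claim to a dlt model of an arbitrary log canonical pair.
\end{proof}

\begin{cor}\label{termination}
Suppose that, in every dimension, the minimal log discrepancies of $\Q$-factorial terminal varieties without boundary satisfy the ACC and LSC. Then every sequence of flips of a projective log canonical pair with rational boundary terminates.
\end{cor}

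\begin{proof}
Let $(X,\Delta)$ be such a pair, and let $\Gamma$ be the finite set of coefficients of $\Delta$. By \cite{sho}, termination follows from LSC and the ACC for log canonical pairs of dimension at most $\dim X$ with coefficients in $\Gamma$. These hold by Theorems \ref{lsc} and \ref{main}.
\end{proof}

\begin{rem}
Corollary \ref{termination} has weaker hypotheses on the singularities than the reduction in \cite{hl}, but that reduction works in a fixed dimension and ours does not. For klt pairs of dimension $n$ with coefficients of the form $1-1/m$, Proposition \ref{remove} shows that the ACC already follows from the terminal case in dimension $n+2$.
\end{rem}

\end{document}
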